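# RIGIDITY OF LANDAU'S SOLUTIONS WITHOUT EXACT SCALE INVARIANCE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction.

This paper concerns the steady Navier–Stokes system
$$-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \operatorname{div}u=0 \tag{1}$$
in $R^3\setminus\{0\}$. If $u$ is a solution, so is $u_\lambda(x)=\lambda u(\lambda x)$, and $u$ is fixed by all these rescalings exactly when $u+x\cdot\nabla u=0$. The momentum flux
$$b=\int_{|x|=r}\big(u\otimes u+pI-\nabla u-(\nabla u)^T\big)\frac{x}{|x|} \tag{2}$$
does not depend on $r$ and is unchanged by rescaling. For each $b\in R^3$, Landau [L] found an axi-symmetric $(-1)$-homogeneous solution $U^b$ with flux $b$; see (8) and (9) below. We count $U^0=0$ as a Landau solution. Šverák [Sv, Theorem 1] proved that every smooth $(-1)$-homogeneous solution of (1) in $R^3\setminus\{0\}$ is one of the $U^b$.

We show that the identity $u+x\cdot\nabla u=0$ in this theorem can be replaced by an inequality.

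**Theorem 1.** *For each $M>0$ there is $\varepsilon=\varepsilon(M)>0$ with the following property. Let $u$ be a smooth solution of (1) in $R^3\setminus\{0\}$ such that $|u|\le M$ on the unit sphere and*
$$|u(x)+x\cdot\nabla u(x)|\le\frac{\varepsilon}{|x|}\qquad\text{for all }x\ne0. \tag{3}$$
*Then $u$ is a Landau solution.*

The number $M$ is arbitrary, and no symmetry or periodicity is assumed. Šverák's theorem, which we use in the proof, is the case in which the left-hand side of (3) vanishes.

In [Sv, Section 7] it is asked whether every solution with
$$|u(x)|\le C|x|^{-1} \tag{4}$$
is a Landau solution. As a first step, it is conjectured there on numerical grounds that the $U^b$ are infinitesimally rigid in the class (4), so that nothing bifurcates from them. We answer the question in a neighborhood of the whole Landau family, and we prove the conjecture on infinitesimal rigidity.

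**Theorem 2.** *For each $b\in R^3$ there is $\varepsilon>0$ such that every smooth solution of (1) in $R^3\setminus\{0\}$ with $|u(x)-U^b(x)|\le\varepsilon|x|^{-1}$ is a Landau solution.*

**Theorem 3.** *Let $b\in R^3$ be arbitrary, and let $z$ be a smooth solution of*
$$-\Delta z+U^b\cdot\nabla z+z\cdot\nabla U^b+\nabla\tilde p=0,\qquad\operatorname{div}z=0 \tag{5}$$
*in $R^3\setminus\{0\}$ with $|z(x)|\le C|x|^{-1}$. Then $z=\sum_i c_i\,\partial U^b/\partial b_i$ for some $c\in R^3$.*

The earlier results in this direction require either smallness or an exact symmetry. For small $C$, solutions satisfying (4) are Landau solutions by the work of Korolev and Šverák [KS] and of Miura and Tsai [MT]. The linearization at small Landau solutions was studied further by Jia and Šverák [JS] (see the account in [SZ]). For general $b$, Kwon and Tsai [KT] considered axi-symmetric, discretely self-similar perturbations. They treated the swirl component rigorously and gave numerical evidence against bifurcation in the remaining component.

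The closest work is that of Shi and Zhang [SZ]. They proved Theorem 3 under the additional assumption that $z$ is $(-1)$-homogeneous. They also showed that a solution satisfying (4) is a Landau solution if it is discretely self-similar (possibly up to a rotation) with a factor close to $1$, or rotated self-similar with a small or large rotation rate.

Other extensions of [Sv] go in different directions. Li, Li and Yan [LLY] treat exactly homogeneous solutions with singular rays. In dimensions $n\ge4$ the bound (4) forces $u=0$, see [BGLWX].

The difficulty in Theorem 3 is to exclude solutions which oscillate in $\log|x|$, such as those homogeneous of degree $-1+i\sigma$ with real $\sigma\ne0$. For large $b$ the flow $U^b$ is a thin, fast jet, and (5) is far from the Stokes system. Our main new tool is a monotonicity formula for (5), Lemma 2 in Section 4, whose right-hand side is a sum of squares for every $b$.

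We do not settle the question about (4) for solutions far from the Landau family. Also, the numbers $\varepsilon$ above come from compactness arguments and are not explicit.

Sections 2 and 3 contain applications. The proofs are in Sections 4 and 5, with two calculations deferred to the appendices.

## 2. Absence of bifurcation.

Let $\mathcal S$ be the set of smooth solutions of (1) in $R^3\setminus\{0\}$ for which $\|u\|=\sup|x||u(x)|$ is finite, with the metric given by this norm. The Landau family is connected. It is closed in $\mathcal S$ by Šverák's theorem, and open by Theorem 2. This gives:

**Corollary 1.** *The Landau solutions form a connected component of $\mathcal S$. In particular, a continuous curve in $\mathcal S$ which contains one Landau solution consists of Landau solutions.*

To compare Theorem 1 with [SZ], put
$$g(t,y)=e^tu(e^ty),\qquad t\in R,\ y\in S^2.$$
Then (3) says that $|g_t|\le\varepsilon$. If $\|u\|\le M$, interior estimates bound the first and second derivatives of $g$ by a constant $C(M)$.

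If $u=u_\lambda$ for one $\lambda>1$, then $g$ is periodic in $t$ with period $\log\lambda$, and so $|g_t|\le C(M)\log\lambda$. If $u$ is invariant under dilations combined with rotations at rate $\omega$, then $|g_t|\le C(M)|\omega|$, and $g$ has period $2\pi/|\omega|$. Thus the rigidity for $\lambda$ near $1$, and for small or large $\omega$, follows from Theorem 1. (For large $\omega$, [SZ] also gives a threshold linear in $M$, which we do not recover.)

## 3. Behavior near $\infty$ and near an isolated singularity.

In [KS] and [MT] the leading term of a small solution, at infinity and at a point singularity respectively, is identified as a Landau solution, with an error smaller by a power of $|x|$. The next result applies to solutions of any size.

**Theorem 4.** *For each $M>0$ there are $\varepsilon,\delta>0$ with the following properties.*

*(i) Let $u$ be a smooth solution of (1) in $\{|x|>R\}$ with flux $b$, and assume that*
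$$\liminf_{r\to\infty}\ \max_{|x|=r}|x||u|<M,\qquad \limsup_{r\to\infty}\ \max_{|x|=r}|x||u+x\cdot\nabla u|<\varepsilon. \tag{6}$$
*Then $u=U^b+O(|x|^{-1-\delta})$ as $x\to\infty$.*

*(ii) Let $u$ be a smooth solution of (1) in $\{0<|x|<R\}$ with flux $b$, and assume (6) with $r\to0$ in place of $r\to\infty$. Then $u=U^b+O(|x|^{-1+\delta})$ as $x\to0$.*

For example, (6) holds for some $M$ and every $\varepsilon$ whenever $u_\lambda$ converges locally uniformly in $R^3\setminus\{0\}$ as $\lambda\to\infty$. Such a limit is identified in [Sv, Section 3]. Theorem 4 shows that the convergence automatically has a power rate.

Suppose now that $u$ in (ii) is a very weak solution across the origin. Since $u=O(|x|^{-1})$, it solves (1) in the ball with a point force $b$ at the origin [MT, Section 2]. Testing with divergence-free fields gives $b=0$. Hence $u\in L^s$ near the origin for some $s>3$, and the usual regularity theory applies.

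**Corollary 2.** *A very weak solution of (1) in $\{|x|<R\}$ which satisfies the assumptions of Theorem 4(ii) is smooth at the origin.*

## 4. Proof of Theorem 3.

We use the following estimate, in which the pressure does not appear ([ST, Theorem 2.2]; see also [MT, Section 2]). If $-\Delta z+\nabla\tilde p=\operatorname{div}G$ and $\operatorname{div}z=0$ in a ball $B_2$, then
$$\|\nabla z\|_{L^s(B_1)}\le C_s\big(\|G\|_{L^s(B_2)}+\|z\|_{L^1(B_2)}\big),\qquad 1<s<\infty.$$
By differentiation and iteration, a bound for $\sup|u|$ in (1) controls all derivatives of $u$ and $\nabla p$ on smaller sets. The same is true for $z$ and $\nabla\tilde p$ when $G=-(u_1\otimes z+z\otimes u_2)$ and $u_1,u_2$ are bounded together with their derivatives. We refer to these facts as the interior estimates.

**The equations on the cylinder.** Write $x=ry$ with $y\in S^2$ and $t=\log r$. Write the velocity as $r^{-1}(v+fy)$, with $v(t,y)$ tangent to $S^2$, and the pressure as $r^{-2}p(t,y)$. From now until the end of the proof of Lemma 2, the operators $\nabla,\operatorname{div},\operatorname{curl},\Delta$ and all integrals refer to $S^2$. We denote by $J$ the rotation by $\pi/2$ in the tangent planes. The system (1) becomes (see Appendix 1, or [SZ, Section 2])
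$$\begin{aligned}
-v_{tt}+(1+f)v_t-J\nabla\operatorname{curl}v+(\operatorname{curl}v)Jv+\nabla\big(p+\tfrac12|v|^2-f+f_t\big)&=0,\\
-f_{tt}+(f-1)f_t-\Delta f+v\cdot\nabla f-|v|^2-f^2+p_t-2p&=0,\\
\operatorname{div}v+f+f_t&=0 .
\end{aligned} \tag{7}$$

The Landau solutions are given by $v=V$, $f=w-2$, $p=w-2-\frac12|V|^2$, where
$$w(y)=\frac{2(1-|a|^2)}{(1-a\cdot y)^2},\qquad V=\nabla\log w,\qquad a\in R^3,\ |a|<1. \tag{8}$$
We have $\operatorname{div}V=2-w$, and the standard metric multiplied by $w/2$ is isometric to the standard metric [Sv, Section 4]. The classical formula for the flux ([B, p. 209], [MT, Section 1]) reads, with $s=|a|$,
$$b=16\pi\Big(\frac1s-\frac1{2s^2}\log\frac{1+s}{1-s}+\frac{4s}{3(1-s^2)}\Big)\frac as=16\pi\sum_{j\ge0}\Big(\frac43-\frac1{2j+3}\Big)|a|^{2j}a. \tag{9}$$
The coefficients in the last sum are at least $1$. Hence $a\mapsto b$ is a diffeomorphism of the open unit ball onto $R^3$, and $U^b$ depends smoothly on $b$.

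**The linearized equations.** Fix $b$. From now on $v,f,p$ denote the components of a solution of (5), so that $z=r^{-1}(v+fy)$ and $\tilde p=r^{-2}p$. Our basic unknown is
$$X=v/w .$$
Dividing the transverse velocity by the profile of the main flow is a device from the theory of steady boundary layers, see [GN], [GI]. With $X$ we associate the quantities
$$\begin{gathered}
N=\frac{\operatorname{div}(wX)}{w},\qquad \xi=\frac{\operatorname{curl}(wX)}{w},\qquad A=V\cdot X,\qquad B=JV\cdot X,\\
\rho=\operatorname{div}X=N-A,\qquad \beta=\nabla N+wX,\qquad\gamma=J\nabla\xi .
\end{gathered} \tag{10}$$
We also set $q=p+V\cdot v-f+f_t$.

Since $\operatorname{curl}V=0$ and $\nabla w=wV$, the linearization of the first equation of (7) is
$$\nabla q=w\gamma-w^2X_t+w(X_t+X_{tt}). \tag{11}$$
Taking the curl, and using $\operatorname{curl}(w^2X)=w^2(\xi+B)$, we get
$$\operatorname{div}(w\nabla\xi)-w^2(\xi+B)_t+w(\xi_t+\xi_{tt})=0. \tag{12}$$

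The linearization of the second equation of (7), with $p$ expressed through $q$, is
$$-\Delta f+V\cdot\nabla f-2f_{tt}+wf_t-2(w-1)f+w^2A-wA_t=2q-q_t .$$
We apply $1+\partial_t$ to it. The third equation of (7) gives $(1+\partial_t)f=-wN$. Moreover
$$(\Delta-V\cdot\nabla)(wN)=\operatorname{div}(w\nabla N)+(2-w)wN,\qquad\operatorname{div}(w^2X)=w^2(N+A).$$
The result is
$$\operatorname{div}(w\beta)-w^2\rho_t+w(2N_{tt}-A_{tt}-A_t)=\Lambda q,\qquad\Lambda=2+\partial_t-\partial_t^2 . \tag{13}$$

**Complex notation.** We regard the tangent bundle $T$ of $S^2$ as a Hermitian line bundle, with $i=J$. Sections of the powers $T^k$ can then be multiplied and conjugated like complex numbers. In a positively oriented orthonormal frame, set
$$\bar\partial=\nabla_1+i\nabla_2,\qquad\partial=\nabla_1-i\nabla_2,$$
where $\nabla_1,\nabla_2$ are covariant derivatives. These operators are independent of the frame when viewed as maps from sections of $T^k$ to sections of $T^{k+1}$ and $T^{k-1}$, respectively. They obey the Leibniz rule.

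For a real function $\varphi$ we have $\bar\partial\varphi=\nabla\varphi$. For a vector field $X$ we have $\partial X=\operatorname{div}X+i\operatorname{curl}X$. With the scalar product $Y\cdot Z=\operatorname{Re}(Y\bar Z)$,
$$\int\bar\partial Y\cdot Z=-\int Y\cdot\partial Z,\qquad\partial\bar\partial X=\bar\partial\partial X+2X. \tag{14}$$
The second formula is the Ricci identity for vector fields on a surface of curvature $1$. Products written without a dot are complex products.

The Hessian of $h=1-a\cdot y$ is a multiple of the metric, so $\bar\partial^2h=0$. Since $V=-2\bar\partial h/h$, we obtain the last of the relations
$$\bar\partial w=wV,\qquad\partial V=\bar\partial\bar V=2-w,\qquad\bar\partial V=\tfrac12V^2. \tag{15}$$
Finally, we put
$$S=\bar\partial X .$$
From (10) and (15) we have
$$\partial(wX)=w(N+i\xi),\qquad\bar VX=A+iB,\qquad\bar\partial(A+iB)=(2-w)X+\bar VS. \tag{16}$$

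**Lemma 1.** *Every smooth vector field $X$ on $S^2$ satisfies*
$$\int w\big(N^2+\xi^2-w|X|^2\big)=\int w|S|^2, \tag{17}$$
$$\int w(NA-\xi B)=\frac14\int w(A^2-B^2), \tag{18}$$
$$\int w\big(\beta\cdot\nabla\rho+\nabla\xi\cdot\nabla(\xi+B)+2\xi^2\big)=\int w\Big(|\beta|^2+|\gamma|^2+\big(1+\tfrac w2\big)|S|^2\Big). \tag{19}$$

The proof is given in Appendix 2.

By a *quadratic functional* we mean the integral over $\{t\}\times S^2$ of a quadratic form in $X$ and finitely many of its derivatives in $t$ and $y$, with smooth coefficients depending only on $y$.

**Lemma 2.** *There is a quadratic functional $\mathcal E$ such that every smooth solution of (5) satisfies $-d\mathcal E/dt=\mathcal D$, where*
$$\begin{aligned}
\mathcal D=\int w\Big(&|\beta|^2+|\gamma|^2+\tfrac w2|S|^2+\big|S+\tfrac12VX_t\big|^2+|S_t|^2\\
&+\big(N_t-\tfrac12A_t\big)^2+\big(\xi_t-\tfrac12B_t\big)^2+3|X_t|^2+|X_{tt}|^2\Big).
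\end{aligned} \tag{20}$$

*Proof.* Write $P\simeq Q$ when $P-Q$ is the $t$-derivative of a quadratic functional. We must show that $\mathcal D\simeq0$.

Multiply (13) by $-\rho$ and integrate. We have $\int w^2\rho\rho_t\simeq0$ and $\int wA_t\rho\simeq-\int wAN_t$. Therefore
$$0\simeq\int w\big(\beta\cdot\nabla\rho+(2N_t-A_t)(N_t-A_t)-AN_t\big)+\int\rho\,\Lambda q. \tag{21}$$

Since $\rho=\operatorname{div}X$, the last integral equals $-\int X\cdot\Lambda\nabla q$, and we can insert (11). For any function $\varphi$ we have $-\int wX\cdot J\nabla\varphi=\int w\xi\varphi$. Also $\Lambda(\partial_t+\partial_t^2)=2\partial_t+3\partial_t^2-\partial_t^4$. Hence
$$\begin{aligned}
\int\rho\,\Lambda q&=\int w\xi\Lambda\xi+\int w^2X\cdot(2X_t+X_{tt}-X_{ttt})-\int wX\cdot(2X_t+3X_{tt}-X_{tttt})\\
&\simeq\int w\big(2\xi^2+\xi_t^2+(3-w)|X_t|^2+|X_{tt}|^2\big).
\end{aligned} \tag{22}$$

Next, multiply (12) by $-(\xi+B)$ and integrate. This gives
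$$0\simeq\int w\big(\nabla\xi\cdot\nabla(\xi+B)+\xi_t(\xi_t+B_t)-B\xi_t\big). \tag{23}$$

Adding (21) and (23) and using (22), we find
$$0\simeq I_0+I_1+I_2+\int w|X_{tt}|^2 .$$
Here $I_0$ is the left-hand side of (19), and
$$\begin{aligned}
I_1&=-\int w(AN_t+B\xi_t),\\
I_2&=\int w\big(2N_t^2-3N_tA_t+A_t^2+2\xi_t^2+\xi_tB_t+(3-w)|X_t|^2\big).
\end{aligned}$$

By (14) and (16),
$$I_1=-\int(A+iB)\cdot\partial(wX_t)=\int w\big((2-w)X+\bar VS\big)\cdot X_t\simeq\int w\,S\cdot(VX_t).$$

In $I_2$ we use (17) for the field $X_t$. We then add the integral
$$\int w\big(2N_tA_t-2\xi_tB_t-\tfrac12A_t^2+\tfrac12B_t^2\big),$$
which vanishes by (18). As $A_t^2+B_t^2=|VX_t|^2$, we obtain
$$I_2=\int w\Big(\big(N_t-\tfrac12A_t\big)^2+\big(\xi_t-\tfrac12B_t\big)^2+\tfrac14|VX_t|^2+|S_t|^2+3|X_t|^2\Big).$$

It remains to replace $I_0$ by the right-hand side of (19) and to note that
$$|S|^2+S\cdot(VX_t)+\tfrac14|VX_t|^2=\big|S+\tfrac12VX_t\big|^2 .$$
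The sum is (20). ∎

**End of the proof.** Call a smooth solution $z$ of (5) in $R^3\setminus\{0\}$ *bounded* if $|x||z|$ is bounded. Its linearized flux is
$$\ell(z)=\int_{|x|=r}\big(U^b\otimes z+z\otimes U^b+\tilde pI-\nabla z-(\nabla z)^T\big)\frac x{|x|}.$$
This vector does not depend on $r$ or on the additive constant in $\tilde p$, and $\ell(z_\lambda)=\ell(z)$. For $c\in R^3$ let $z^c=\sum c_i\,\partial U^b/\partial b_i$. Differentiating (1) and (2) in $b$, we see that $z^c$ is a bounded solution with $\ell(z^c)=c$.

Let $\mathcal K$ be the linear space of bounded solutions with $\mathcal D\equiv0$. For $z\in\mathcal K$, formula (20) gives $X_t=0$ and $\beta=0$. Thus $N$ is independent of $t$ and $v=-\nabla N$. The only bounded solution of $f+f_t=-wN$ is $f=-wN$, so $N$ determines $z$. Taking the divergence of $v=-\nabla N$ gives
$$\Delta N+wN=0 .$$
This is the equation for eigenfunctions with eigenvalue $2$ of the round metric with conformal factor $w/2$, which also appears in the homogeneous case treated in [SZ]. Its solution space has dimension $3$. Hence $\dim\mathcal K\le3$.

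The fields $z^c$ are homogeneous, so for them $\mathcal E$ is constant, and they lie in $\mathcal K$ by Lemma 2. Therefore $\mathcal K=\{z^c: c\in R^3\}$. In particular,
$$z\in\mathcal K\ \text{ and }\ \ell(z)=0\quad\Longrightarrow\quad z=0. \tag{24}$$

Now let $z$ be any bounded solution. After subtracting $z^c$ with $c=\ell(z)$, we may assume $\ell(z)=0$. By the interior estimates and scaling, each derivative of $X$ is bounded on $R\times S^2$. So $\mathcal E$ is bounded, and Lemma 2 gives
$$\int_{-\infty}^\infty\mathcal D\,dt<\infty .$$

Let $|t_j|\to\infty$ and $\lambda_j=e^{t_j}$. Rescaling by $\lambda_j$ is translation by $t_j$ on the cylinder. A subsequence of $z_{\lambda_j}$, with the pressures normalized by constants, converges in $C^\infty_{\rm loc}(R^3\setminus\{0\})$ to a bounded solution with zero linearized flux. The limit has $\mathcal D\equiv0$, because the above integral is finite. By (24) the limit is zero.

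It follows that $\mathcal E(t)\to0$ both as $t\to\infty$ and as $t\to-\infty$. Since $\mathcal E$ is monotone, it is constant. Hence $z\in\mathcal K$, and $z=0$ by (24). This proves Theorem 3. ∎

## 5. Proofs of Theorems 1, 2 and 4.

We pass to the non-linear problem by a compactness argument of the kind used for uniqueness of tangent cones in [AA]. As in [KS], [MT] and [SZ], we compare a solution with the Landau solution of the same flux. For a smooth solution $u$ of (1) in a spherical shell, with flux $b$, set
$$\mu(t)=\max_{|x|=e^t}|x||u-U^b|,\qquad\nu(t)=\max_{|x|=e^t}|x||u+x\cdot\nabla u| .$$
These functions are continuous, and rescaling $u$ translates them in $t$. The two lemmas below can therefore be applied with any point in place of $t=0$.

**Lemma 3.** *For each $K>0$ there are $L\ge1$ and $\eta\in(0,1)$ with the following property. If $u$ solves (1) for $|t|\le L$, with $|b|\le K$ and $\max_{[-L,L]}\mu\le\eta$, then*
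$$\mu(0)\le\tfrac12\max_{[-L,L]}\mu .$$

*Proof.* Otherwise there are solutions $u_j$, defined for $|t|\le j$, with fluxes $|b_j|\le K$ and
$$0<\eta_j:=\max_{[-j,j]}\mu_j\le1/j,\qquad\mu_j(0)>\eta_j/2 .$$
We may assume $b_j\to b$. The fields $z_j=(u_j-U^{b_j})/\eta_j$ are divergence-free and satisfy $|z_j|\le|x|^{-1}$.

Let $\tilde p_j$ be the difference of the two pressures divided by $\eta_j$. The tensor
$$u_j\otimes z_j+z_j\otimes U^{b_j}+\tilde p_jI-\nabla z_j-(\nabla z_j)^T$$
is divergence-free. Its flux through the unit sphere is $(b_j-b_j)/\eta_j=0$.

By the interior estimates, $u_j\to U^b$ in $C^\infty_{\rm loc}(R^3\setminus\{0\})$, and a subsequence of $z_j$ converges in the same sense to a bounded solution $z$ of (5). This solution has $\ell(z)=0$ and $\max_{|x|=1}|z|\ge\frac12$. But Theorem 3 gives $z=z^c$ with $c=\ell(z)=0$, a contradiction. ∎

**Lemma 4.** *For any $K,M',\eta>0$ there is $\varepsilon\in(0,1)$ with the following property. If $u$ solves (1) and $\nu(t)\le\varepsilon$ for $|t|\le1/\varepsilon$, and if $|b|\le K$ and $\mu(0)\le M'$, then $\mu(0)<\eta$.*

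*Proof.* Otherwise there are such solutions $u_j$ with $\varepsilon_j\to0$, $b_j\to b$ and $\eta\le\mu_j(0)\le M'$. Integrating along rays gives $\mu_j(t)\le M'+1$ for $|t|\le1/\varepsilon_j$. By the interior estimates, a subsequence converges in $C^\infty_{\rm loc}(R^3\setminus\{0\})$ to a solution with flux $b$ and $\nu\equiv0$. By Šverák's theorem this solution is $U^b$. Hence $\mu_j(0)\to0$ along the subsequence, a contradiction. ∎

**Proof of Theorem 1.** We first choose the constants. By the interior estimates there is $K=K(M)$ such that $|b|\le K$ for every solution with $|x||u|\le M+1$ in the shell $|t|\le1$. Let $L,\eta$ be given by Lemma 3, and put
$$M'=M+1+\max_{|b|\le K}\|U^b\| .$$
Let $\varepsilon$ be given by Lemma 4.

Let $u$ satisfy the assumptions of the theorem. Since $\nu\le\varepsilon<1$, integration along rays gives $|x||u|\le M+1$ for $|t|\le1$. Hence $|b|\le K$ and $\mu(0)\le M'$.

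By Lemma 4, the function $\mu$ takes no value in the interval $[\eta,M']$. As it is continuous, $\mu<\eta$ on all of $R$. Lemma 3, applied at every $t$, now gives $\sup\mu\le\frac12\sup\mu$. Thus $\mu\equiv0$, that is, $u=U^b$. ∎

**Proof of Theorem 2.** Let $\|u-U^{b_0}\|\le\varepsilon\le1$, and let $b$ be the flux of $u$. The interior estimates for $u-U^{b_0}$ give $|b-b_0|\le C(b_0)\varepsilon$. Since $U^b$ is smooth in $b$, it follows that $\sup\mu\le C'(b_0)\varepsilon$. For small $\varepsilon$, Lemma 3 with $K=|b_0|+1$ applies at every $t$, and again $\mu\equiv0$. ∎

**Proof of Theorem 4.** We use the constants from the proof of Theorem 1. In case (i), by (6) we can choose $t_0$ so that $|x||u|\le M$ on the sphere $|x|=e^{t_0}$, and so that $u$ is defined and $\nu\le\varepsilon$ for $t\ge t_0-1/\varepsilon$. As before, $|b|\le K$ and $\mu(t_0)\le M'$. Lemma 4 and continuity then give $\mu<\eta$ on $[t_0,\infty)$.

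Let $m(t)=\sup_{s\ge t}\mu(s)$. By Lemma 3,
$$m(t+L)\le\tfrac12m(t)\qquad\text{for }t\ge t_0 .$$
Hence $\mu(t)=O(e^{-\delta t})$ with $\delta=(\log2)/L$, which is (i). The statements of Lemmas 3 and 4 are symmetric in $t$, so the same argument on a half-line $(-\infty,t_0]$ proves (ii). ∎

## 6. Open problems.

By Corollary 1, the question from [Sv] about solutions satisfying (4) is equivalent to the following one.

*Is the set $\mathcal S$ connected?*

A non-linear version of Lemma 2 might decide this, but we do not have one. Our calculation depends on the relations (15), which are special to the Landau solutions.

The sign in Lemma 2 holds for all $b$, whereas our compactness arguments give no control as $|b|\to\infty$. This suggests a second question.

*Can $\varepsilon$ in Theorem 2 and $\delta$ in Theorem 4 be chosen independently of the size of the solution?*

## Appendix 1.

We derive (7). Let $u=r^{-1}Y(t,y)$ with $Y=v+fy$. Denote by $\Delta_S$ the spherical Laplacian acting on each Cartesian component. On the left-hand sides below the operators are Euclidean and the pressure is $r^{-2}p$; on the right-hand sides they are spherical. We have
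$$\begin{aligned}
r^2\operatorname{div}u&=\operatorname{div}v+f+f_t,\\
r^3\Delta u&=Y_{tt}-Y_t+\Delta_SY,\\
r^3\,u\cdot\nabla u&=f(Y_t-Y)+\nabla_vv+fv+(v\cdot\nabla f-|v|^2)\,y,\\
r^3\,\nabla(r^{-2}p)&=\nabla p+(p_t-2p)\,y .
\end{aligned}$$
The decomposition of $\Delta_SY$ into tangential and normal parts is computed in [Sv, Appendix 1]:
$$\Delta_SY=\nabla\operatorname{div}v+J\nabla\operatorname{curl}v+2\nabla f+(\Delta f-2f-2\operatorname{div}v)\,y .$$
We substitute $\operatorname{div}v=-f-f_t$ and $\nabla_vv=(\operatorname{curl}v)Jv+\frac12\nabla|v|^2$. The tangential and normal parts of the momentum equation are then the first two equations of (7).

## Appendix 2.

Here we prove Lemma 1. Put $Z=A+iB=\bar VX$, so that $\partial X=N+i\xi-Z$. By (14) and (16),
$$\partial S=\bar\partial(N+i\xi)-\bar\partial Z+2X=\bar\partial(N+i\xi)+wX-\bar VS .$$
Since $\partial w=w\bar V$, this says that
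$$\partial(wS)=w\big(\bar\partial(N+i\xi)+wX\big)=w(\beta+\gamma). \tag{25}$$

*Proof of (17).* By (14), (25) and (16),
$$\int w|S|^2=-\int\partial(wS)\cdot X=\int(N+i\xi)\cdot\partial(wX)-\int w^2|X|^2=\int w\big(N^2+\xi^2-w|X|^2\big).$$

*Proof of (18).* By (15) we have $\partial(\bar V/w)=-\bar V^2/(2w)$. Hence
$$\int w(N+i\xi)Z=\int\frac{\bar V}{2w}\,\partial\big((wX)^2\big)=\frac14\int wZ^2 .$$
The real part of this identity is (18).

*Proof of (19).* Denote the left-hand side by $I_0$. Since $\bar\partial A=\bar\partial N-\bar\partial\rho=\beta-wX-\bar\partial\rho$, the last formula in (16) gives
$$i\bar\partial B=2X+\bar VS-\beta+\bar\partial\rho .$$
We also have $\nabla\xi\cdot\nabla(\xi+B)=|\gamma|^2+\gamma\cdot(i\bar\partial B)$ and $\int w\,\gamma\cdot X=-\int w\xi^2$. Therefore
$$I_0=\int w\Big((\beta+\gamma)\cdot\bar\partial\rho+|\gamma|^2-\beta\cdot\gamma+\gamma\cdot(\bar VS)\Big). \tag{26}$$

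By (25), the first term in (26) equals $-\int wS\cdot\bar\partial^2\rho$. To compute $\bar\partial^2\rho$ we write $\rho=N-\frac12(Z+\bar Z)$. From (15) and (16),
$$\begin{aligned}
\bar\partial^2N&=\bar\partial\beta-wVX-wS,\\
\bar\partial^2Z&=-wVX+2(2-w)S+\bar V\bar\partial S,\\
\bar\partial\bar Z&=\tfrac12V^2\bar X+V\,\overline{\partial X}=V\big(N-i\xi-\tfrac12\bar Z\big).
\end{aligned}$$
When we apply $\bar\partial$ to the last line, the terms coming from $\bar\partial V$ and from $\bar\partial\bar Z$ cancel. This leaves
$$\bar\partial^2\bar Z=V\,\bar\partial(N-i\xi)=V(\beta-\gamma-wX).$$
Combining these formulae, we get
$$\bar\partial^2\rho=\bar\partial\beta-2S-\tfrac12\bar V\bar\partial S-\tfrac12V(\beta-\gamma). \tag{27}$$

Two more integrations by parts, using (25) and $\partial V=2-w$, give
$$-\int wS\cdot\bar\partial\beta=\int w(\beta+\gamma)\cdot\beta,$$
$$\int wS\cdot(\bar V\bar\partial S)=-\int\partial(wVS)\cdot S=-\int w\Big((2-w)|S|^2+(\beta+\gamma)\cdot(\bar VS)\Big).$$
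Moreover $S\cdot\big(V(\beta-\gamma)\big)=(\beta-\gamma)\cdot(\bar VS)$. Thus (27) yields
$$-\int wS\cdot\bar\partial^2\rho=\int w\Big(|\beta|^2+\beta\cdot\gamma+\big(1+\tfrac w2\big)|S|^2-\gamma\cdot(\bar VS)\Big).$$
When this is inserted in (26), the terms $\beta\cdot\gamma$ and $\gamma\cdot(\bar VS)$ cancel, and we obtain (19). ∎
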